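\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,enumitem,mathtools}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
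\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\setlist[enumerate]{leftmargin=*}

\title[Logarithmic tangent sheaves]
{Normal projective pairs with pseudo-effective logarithmic tangent sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let \(X\) be a normal projective variety and \(D\) a reduced divisor such that \(X_{\reg}\setminus D\) is not log uniruled (e.g., \((X,D)\) is log canonical and \(K_X+D\) is pseudo-effective). We prove that \(T_X(-\log D)\) is pseudo-effective if and only if it contains a non-zero Hermitian flat subsheaf. The dimension and the singularities are arbitrary. Moreover, we describe these pairs geometrically when \(X\) is smooth or a surface.
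\end{abstract}

\maketitle

\section{Introduction}

All varieties are defined over \(\CC\). Positivity of the tangent bundle usually produces rational curves. On a variety which is not covered by rational curves, one therefore expects even the weakest form of positivity to come from flat directions. We confirm this expectation for varieties with arbitrary normal singularities and an arbitrary reduced boundary.

\begin{definition}[{cf.~\cite[Definition~3.5]{HP20}}]
Let \(\cE\) be a reflexive sheaf on a normal projective variety \(X\) with an ample divisor \(H\). It is \emph{pseudo-effective} if for every \(c>0\) there are positive integers \(m,k\) with \(m>ck\) and
\[
H^0(X,\Sym^{[m]}\cE\otimes\cO_X(kH))\neq0.
\]
For a vector bundle, this means that \(\cO_{\PP(\cE)}(1)\) is pseudo-effective. We call \(\cE\) \emph{Hermitian flat} if \(\cE|_{X_{\reg}}\) is the vector bundle of a unitary representation of \(\pi_1(X_{\reg})\).
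\end{definition}

Jia, Lee and Zhong proved in \cite{JLZ23} that a non-uniruled smooth projective surface \(S\) has pseudo-effective tangent bundle exactly when it is minimal with \(c_2(S)=0\). In that case \(\kappa(\PP(T_S),\cO(1))=1-\kappa(S)\), and an \'etale cover of \(S\) is an abelian surface or the product of an elliptic curve and a curve of higher genus. For a non-uniruled projective manifold \(X\) of any dimension, H\"oring and Peternell \cite{HP21} showed that a pseudo-effective \(T_X\) has a non-zero direct summand with \(c_1=0\). Beauville and Liu conjectured that \(T_X\) then has a non-zero unitary flat subbundle after an \'etale cover \cite[Conjecture~1]{BL23}. They reduced this to a conjecture of Pereira and Touzet \cite{PT13}, and so obtained it in dimension at most five.

These results concern smooth varieties without boundary. To go further, we use the following analogue of uniruledness.

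\begin{definition}
A quasi-projective variety \(M\) is \emph{log uniruled} if \(K_{\overline M}+\Delta\) is not pseudo-effective, where \((\overline M,\Delta)\) is a simple normal crossing (snc) compactification of a resolution of \(M\).
\end{definition}

For projective \(M\) this is the usual notion, by \cite{BDPP13}. If \(D\) is a reduced divisor on a normal projective variety \(X\), then \(X_{\reg}\setminus D\) is not log uniruled in each of the following cases: \(X\) is not uniruled; \((X,D)\) is log canonical with \(K_X+D\) pseudo-effective; \(X_{\reg}\setminus D\) has non-negative logarithmic Kodaira dimension.

\begin{question}
Suppose that \(X_{\reg}\setminus D\) is not log uniruled. When is the sheaf \(T_X(-\log D)\) of vector fields tangent to \(D\) pseudo-effective?
\end{question}

Minimality, the vanishing of \(c_2\) and the existence of a direct summand with \(c_1=0\) all fail already for snc surface pairs (see Example~\ref{exa:conic}). Our main result gives the answer in general.

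\begin{theorem}\label{thm:main}
Let \(X\) be a normal projective variety and \(D\) a reduced divisor, possibly zero, such that \(X_{\reg}\setminus D\) is not log uniruled. Then the following are equivalent.
\begin{enumerate}
\item The sheaf \(T_X(-\log D)\) is pseudo-effective.
\item The sheaf \(T_X(-\log D)\) contains a non-zero Hermitian flat subsheaf.
\end{enumerate}
Moreover, if \(X\) is smooth (with no condition on the singularities of \(D\)), they are equivalent to the following.
\begin{enumerate}[resume]
\item At least one of (a) and (b) holds.
\begin{enumerate}
\item \(\CC^*\) acts non-trivially and algebraically on a finite \'etale cover of \(X\), preserving the preimage of \(D\).
\item The universal cover of \((X,D)\) is \((\CC^r\times Y,\CC^r\times D_Y)\) with \(r>0\), and \(\pi_1(X)\) acts diagonally, by affine isometries on \(\CC^r\).
\end{enumerate}
\end{enumerate}
\end{theorem}

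For instance, if \(D\subset\PP^n\) is any hypersurface whose complement has non-negative logarithmic Kodaira dimension, then \(T_{\PP^n}(-\log D)\) is pseudo-effective exactly when \(D\) is invariant under a one-dimensional torus. In dimension two, we extend the structure theorem and the non-vanishing theorem of \cite{JLZ23} to all normal pairs. Write \(\kappa(\cE)\) for the transcendence degree of \(\bigoplus_mH^0(X,\Sym^{[m]}\cE)\) minus one.

\begin{corollary}\label{cor:surface}
In Theorem~\ref{thm:main}, let \(X\) be a normal surface. Then the following are equivalent.
\begin{enumerate}
\item The sheaf \(T_X(-\log D)\) is pseudo-effective.
\item \(H^0(X,\Sym^{[m]}T_X(-\log D))\neq0\) for some \(m>0\).
\item A semi-abelian variety of positive dimension acts faithfully on a quasi-\'etale cover of \(X\), preserving the preimage of \(D\).
\end{enumerate}
In this case \(\kappa(T_X(-\log D))=d-1\), where \(d\in\{1,2\}\) is the largest dimension of a group as in (3).
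\end{corollary}

The first equivalence in Theorem~\ref{thm:main} is a special case of a statement on foliations, in which the ambient variety may be log uniruled.

\begin{theorem}\label{thm:fol}
Let \(X\) be a normal projective variety, \(D\) a reduced divisor, and \(\cF\subseteq T_X(-\log D)\) a saturated subsheaf closed under the Lie bracket. Let \(U_0\subseteq X_{\reg}\) be an open set whose complement in \(X\) has codimension at least two, and put \(X^\circ\coloneqq U_0\setminus D\). Assume that
\begin{itemize}
\item[\((*)\)] \(X^\circ\) has no covering algebraic family of closed subvarieties of positive dimension whose very general member is log uniruled and tangent to \(\cF\).
\end{itemize}
Then a reflexive subsheaf of \(\cF\) is pseudo-effective if and only if it contains a non-zero Hermitian flat subsheaf.
\end{theorem}

The paper is organised as follows. Section~\ref{sec:pre} fixes the notation, and Section~\ref{sec:slope} translates \((*)\) into a statement on slopes. In Section~\ref{sec:van} we prove a vanishing theorem for non-flat sheaves of slope zero. Section~\ref{sec:stable} restricts the holonomy of such sheaves inside \(\cF\). We prove Theorem~\ref{thm:fol} in Section~\ref{sec:proof}, and treat smooth varieties and surfaces in Section~\ref{sec:geom}.

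\begin{remark}[Comparison with earlier work]
The arguments of \cite{HP21,BL23} use that a foliation with \(c_1=0\) on a non-uniruled manifold is regular, polystable and a direct summand of \(T_X\) (cf.~\cite{PT13}). These properties fail for pairs, so we have to work with a holonomy group which need not be reductive. See \cite{CG25} for tensors and stability on log Calabi--Yau manifolds.

We borrow several ideas. Proposition~\ref{prop:vertical} adapts the proof of rational connectedness in \cite{CP19}. Theorem~\ref{thm:van} extends the flatness criteria of Druel \cite{Dru18} and H\"oring--Peternell \cite{HP19}. Its proof compares Narasimhan--Seshadri metrics on different curves, a test for flatness suggested by Balaji and Koll\'ar \cite[\S2]{BK08}. Lemma~\ref{lem:prolong} belongs to Cartan's theory of prolongations (cf.~\cite{KN65}), and the foliation in Lemma~\ref{lem:bend} is a characteristic connection in the sense of Hwang and Mok (cf.~\cite{HM04}). The use of the Shafarevich map and the splitting of the universal cover in Section~\ref{sec:geom} follow \cite{PT13}.

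In dimension at least three, we do not compute \(\kappa(T_X(-\log D))\), and we do not prove a geometric description like Theorem~\ref{thm:main}(3) for singular \(X\).
\end{remark}

\section{Preliminary}\label{sec:pre}

\begin{notation}\label{note:basic}
Let \(X\) be a normal projective variety of dimension \(n\) with a very ample divisor \(H\).
\begin{enumerate}
\item An open subset of \(X_{\reg}\) is \emph{big} if its complement in \(X\) has codimension at least two. A \emph{quasi-\'etale cover} is a finite cover by a normal variety which is \'etale over a big open set. We identify a reflexive sheaf with its restriction to any big open set, and tensor operations are taken in the reflexive sense.
\item Slopes on \(X\) are taken with respect to \(H\). A curve class \(\beta\) on a projective manifold is \emph{movable} if it is non-negative on effective divisors. Harder--Narasimhan filtrations exist for such \(\beta\), and \(\mu_{\beta,\max}\), \(\mu_{\beta,\min}\) are additive in tensor products \cite{GKP16}.
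\item By the logarithmic ramification formula, log uniruledness does not depend on the chosen model, and is unaffected by removing a closed subset of codimension at least two from a smooth variety. Suppose that \(M\) is not log uniruled. The same formula shows that no variety with a dominant generically finite morphism to \(M\) is log uniruled. Neither is the very general member of a covering family of closed subvarieties of \(M\): cut down the parameter space until the family is generically finite over \(M\), and apply adjunction. In particular, \(\mathbb G_a\) cannot act non-trivially on \(M\).
\end{enumerate}
\end{notation}

\begin{notation}[Holonomy]\label{note:hol}
\leavevmode
\begin{enumerate}
\item Let \(\cC\) be the category of semistable reflexive sheaves of slope zero on \(X\), together with \(0\). It is a rigid abelian tensor category. Its simple objects are the stable sheaves, and a sequence in \(\cC\) is exact if and only if it is exact on a big open set.
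\item Let \(\cA\in\cC\). The stalks at points of codimension at most one are fibre functors on the abelian tensor subcategory generated by \(\cA\) and its dual. By Tannaka duality \cite{Del90}, this subcategory is the category of modules over a linear algebraic group \(G\), the \emph{holonomy group} of \(\cA\). The same fibre functors reduce the frame bundle of \(\cA\) to a principal \(G\)-bundle \(P\) over a big open set \(U\). The sheaf corresponding to a \(G\)-module \(M\) restricts to \(P\times^GM\) on \(U\). We denote it by the calligraphic letter \(\cM\).
\item Pulling \(\cA\) back to a quasi-\'etale cover replaces \(G\) by a closed subgroup. For the cover defined by \(P/G^0\), this subgroup lies in \(G^0\). So \(G\) becomes connected after finitely many such covers.
\item A reflexive sheaf which is unitary flat on a big open set is Hermitian flat, since that set has the same fundamental group as \(X_{\reg}\). Sections of a Hermitian flat sheaf are parallel, as one sees on complete intersection curves. By the Lefschetz theorem for \(\pi_1(X_{\reg})\) and \cite{NS65}, a Hermitian flat sheaf is a direct sum of stable Hermitian flat sheaves of slope zero. Hence its subobjects in \(\cC\) are Hermitian flat, and so is its image in any reflexive sheaf with \(\mu_{\max}\leq0\).
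\end{enumerate}
\end{notation}

The next lemma gives the easy implication in Theorem~\ref{thm:fol}.

\begin{lemma}\label{lem:easy}
A reflexive sheaf containing a non-zero Hermitian flat sheaf \(\cE\) is pseudo-effective.
\end{lemma}

\begin{proof}
Fix \(x\in X_{\reg}\) and a basis \(s_i\) of the sections of \(H\) vanishing at \(x\). The manifold \(X_{\reg}\) has a complete K\"ahler metric. Apply the \(L^2\) estimates of \cite{Dem82} to \(\Sym^m\cE\otimes\cO((n+1)H)\) with the weight \(n\log\sum|s_i|^2\). For every \(m\), we get a section of \(\Sym^m\cE\otimes\cO(K_X+(n+1)H)\) on \(X_{\reg}\) which is non-zero at \(x\). It extends to \(X\) by reflexivity. Finally, \(\cO_X(K_X)\) embeds in \(\cO_X(kH)\) for some fixed \(k\).
\end{proof}

\begin{lemma}\label{lem:lead}
Let \(\cE'\) be a saturated subsheaf of a pseudo-effective reflexive sheaf \(\cE\). Suppose that there is \(c>0\) such that
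\[
H^0\big(X,\Sym^a\cE'\otimes\Sym^b(\cE/\cE')\otimes\cO(kH)\big)\neq0\quad\Longrightarrow\quad b\leq ck.
\]
Then \(\cE'\) is pseudo-effective, and in particular non-zero.
\end{lemma}

\begin{proof}
A non-zero section of \(\Sym^m\cE\otimes\cO(kH)\) has a non-zero leading term in one of the displayed spaces, with \(a+b=m\). Embed \(\cE/\cE'\) in a sum of copies of \(\cO(lH)\), where \(l>0\). We obtain a non-zero section of \(\Sym^a\cE'\otimes\cO((k+bl)H)\) with \(a\geq m-ck\) and \(k+bl\leq(1+cl)k\). Now let \(m/k\to\infty\).
\end{proof}

We shall convert vanishing statements into movable classes by duality.

\begin{lemma}\label{lem:mov}
Let \(U\subseteq X\) be big and \(\pi\colon Z\to U\) smooth and projective with connected fibres. Let \(p\colon\overline Z\to X\) extend \(\pi\), where \(\overline Z\) is a smooth projective compactification of \(Z\). Let \(\xi_0,\dots,\xi_s\) be divisors on \(Z\) with a \(\pi\)-ample linear combination. Suppose that there is \(c>0\) such that, for all integers \(a_i,k\),
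\[
H^0\Big(Z,\sum a_i\xi_i+k\pi^*H\Big)\neq0\quad\Longrightarrow\quad a_0\leq ck.
\]
Then there is a movable class \(\beta\) on \(\overline Z\) which vanishes on all divisors in \(\overline Z\setminus Z\) and satisfies \(\xi_0\cdot\beta=-1\) and \(\xi_i\cdot\beta=0\) for \(i>0\).
\end{lemma}

\begin{proof}
Let \(N\) be the real vector space with formal basis consisting of the closures of the \(\xi_i\), the divisor \(p^*H\), and the prime divisors in \(\overline Z\setminus Z\). Let \(\nu\colon N\to N^1(\overline Z)\) be the class map. The open cone \(\Omega\subseteq N\) of elements with big class is non-empty, by the relative ampleness. The linear form \(ck-a_0\) is non-negative at the rational points of \(\Omega\), hence on \(\Omega\). Since \(\Omega+\ker\nu=\Omega\), it descends to \(\nu(N)\). By the Hahn--Banach theorem, it extends to a linear form \(\beta\) on \(N^1(\overline Z)\) which is non-negative on the big cone.
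\end{proof}

For a class which vanishes on the divisors in \(\overline Z\setminus Z\), slopes of sheaves on \(Z\) do not depend on the extension to \(\overline Z\).

\section{Subsheaves of positive slope}\label{sec:slope}

In this section, \(X\), \(D\), \(X^\circ\) and \(\cF\) are as in Theorem~\ref{thm:fol}, and \((*)\) is assumed. We use two theorems of Campana and P\u aun.
\begin{itemize}
\item[(A)] A foliation on a projective manifold with \(\mu_{\beta,\min}>0\) for some movable class \(\beta\) has algebraic leaves \cite[Theorem~1.1]{CP19}.
\item[(B)] Let \((M,\Delta)\) be a projective snc pair with \(\Delta\) reduced, and \(g\colon M\to B\) a fibration such that \(K_M+\Delta\) is pseudo-effective on the very general fibre. Let \(\cH\subseteq T_M(-\log\Delta)\) be the saturated subsheaf of vector fields tangent to the general fibres. Then \(\det\cH^\vee\) is pseudo-effective. This is \cite[Theorem~2.11]{CP15}; see also \cite[\S3]{CP19} and \cite[\S4]{Dru17}. Note that \(\det\cH^\vee\) is the canonical class of the foliation defined by \(g\) plus the horizontal part of \(\Delta\).
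\end{itemize}

\begin{proposition}\label{prop:vertical}
Let \((Y,\Delta)\) be a projective snc pair and \(p\colon Y\to X\) a surjective morphism with \(p^{-1}(X\setminus X^\circ)\subseteq\Delta\). Let \(\cF_Y\subseteq T_Y(-\log\Delta)\) consist of the vector fields which \(dp\) maps generically into \(p^*\cF\). If \(\cG\subseteq\cF_Y\) satisfies \(\mu_{\beta,\min}(\cG)>0\) for a movable class \(\beta\), then \(dp(\cG)\) is generically zero.
\end{proposition}

\begin{proof}
We may enlarge \(\cG\) to the part of the Harder--Narasimhan filtration of \(\cF_Y\) with positive slopes. The sheaf \(\cF_Y\) is closed under the bracket, and the induced map \(\bigwedge^2\cG\to\cF_Y/\cG\) vanishes for slope reasons. So the saturation of \(\cG\) in \(T_Y\) is a foliation with \(\mu_{\beta,\min}>0\). By (A), it is defined by a rational fibration \(g\colon Y\dashrightarrow B\).

Let \(M\) be a smooth projective model of the closure of the image of \((p,g)\colon Y\dashrightarrow X\times B\), with the induced map \(h\colon Y\dashrightarrow M\). Only finitely many prime divisors of \(Y\) are mapped by \(h\) into subsets of codimension at least two, and each of them induces a divisorial valuation on \(\CC(M)\). After blowing up \(M\), we may thus assume that there is no such divisor. We may also assume that the preimage \(\Delta_M\) of \(X\setminus X^\circ\) is an snc divisor.

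Suppose that \(dp(\cG)\neq0\). The fibres of \(M\setminus\Delta_M\to B\) then resolve the members of a covering family of closed subvarieties of \(X^\circ\) of positive dimension, tangent to \(\cF\). By \((*)\) and (B), the relative logarithmic tangent sheaf \(\cH\) of \((M,\Delta_M)\to B\) has \(\det\cH^\vee\) pseudo-effective. Therefore \(h^*\det\cH\cdot\beta\leq0\).

Off a subset of codimension two in \(Y\), the map \(h\) is a morphism into the locus where \(\cH\) is a subbundle, and \(h^{-1}(\Delta_M)\subseteq\Delta\). There \(dh\) gives a generically surjective map \(\cG\to h^*\cH\). Hence \(h^*\det\cH\cdot\beta>0\), a contradiction.
\end{proof}

\begin{corollary}\label{cor:det}
We have \(\mu_{\max}(\cF)\leq0\). If \(\cE\subseteq\cF\) has slope zero, then \(\det\cE\) is Hermitian flat.
\end{corollary}

\begin{proof}
Take for \(p\) a log resolution, with \(\Delta=p^{-1}(X\setminus X^\circ)\). Any \(\cE\subseteq\cF\) agrees over a big open set with some \(\cE_Y\subseteq\cF_Y\). By Proposition~\ref{prop:vertical}, \(\cE_Y\) has non-positive degree for every movable class. So \(\det\cE_Y^\vee\) has a singular metric with positive curvature current \(T\), and \(\mu(\cE)\leq0\). If \(\mu(\cE)=0\), then \(\int T\wedge p^*\omega_H^{n-1}=0\), where \(\omega_H\) is the Fubini--Study form. Thus \(T\) vanishes wherever \(p\) is an isomorphism.
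\end{proof}

\section{A vanishing theorem for sheaves of slope zero}\label{sec:van}

This section does not involve the tangent sheaf. We keep Notation~\ref{note:hol} and add the following.

\begin{notation}\label{note:levi}
Assume that \(G\) is connected. Write \(G=L\ltimes R\), where \(L\) is reductive and \(R\) is the unipotent radical, with Lie algebras \(\fl\) and \(\fr\). The irreducible \(G\)-modules are the irreducible modules \(M_\lambda\) of \(L=G/R\), indexed by dominant weights. A simple ideal \(\fs\subseteq\fl\) is such a module. We call \(\fs\) \emph{flat} if the corresponding sheaf is Hermitian flat. Let \(|\lambda|\) be the sum of the values of \(\lambda\) on the positive coroots of all non-flat simple ideals.
\end{notation}

\begin{theorem}\label{thm:van}
Suppose that every character of \(G\) defines a Hermitian flat sheaf.
\begin{enumerate}
\item If \(|\lambda|=0\), then \(\cM_\lambda\) is Hermitian flat.
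\item There is \(c_0>0\) such that \(H^0(X,\cM_\lambda\otimes\cO(kH))\neq0\) implies \(|\lambda|\leq c_0k\).
\end{enumerate}
\end{theorem}

\begin{proof}
Every irreducible module of an adjoint simple group occurs in a tensor power of its Lie algebra. So modules over the product of the flat adjoint factors of \(L\) define Hermitian flat sheaves. If \(|\lambda|=0\), this applies to \(\End M_\lambda\). The multiplication of \(\mathcal End\,\cM_\lambda\) is parallel, so \(\PP(\cM_\lambda)\) is flat with projective unitary monodromy. Together with a flat metric on \(\det\cM_\lambda\), this gives a flat metric on \(\cM_\lambda\). This proves (1). We prove (2) in four steps.

\medskip\noindent\emph{Step 1. Reduction.}
For \(k<0\) there are no sections. If (2) fails, there are non-zero sections \(s_j\) with \(|\lambda_j|>0\) and \(k_j/|\lambda_j|\to0\). Let \(S=\prod S_i\) be the product of the non-flat adjoint factors of \(L\), with Lie algebras \(\fs_i\). By the Borel--Weil theorem, \(s_j\) is a section of a line bundle on a flag bundle, so we may replace it by a power. Thus we may assume that \(M_{\lambda_j}\) is a module over the product of \(L/[L,L]\) and the adjoint group of \(L\). After renaming, \(\lambda_j\) is a weight of \(S\), and
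\[
0\neq s_j\in H^0\big(Z,\cL_{\lambda_j}\otimes\pi^*(\cN_j\otimes\cO(k_jH))\big).
\]
Here \(\cN_j\) is Hermitian flat, \(\pi\colon Z\to U\) is the full flag bundle of the \(S\)-bundle \(P_S\) induced by \(P\), and \(\cL_{\lambda_j}\) is the line bundle with direct image \(\cM_{\lambda_j}\). We may assume that \(\lambda_j/|\lambda_j|\) converges to a real dominant weight \(\lambda\neq0\). Using the flat metric of \(\cN_j\) and local holomorphic frames of the line bundles, we define closed positive currents on \(Z\) by
\[
T_j\coloneqq|\lambda_j|^{-1}dd^c\log|s_j|^2.
\]

\medskip\noindent\emph{Step 2. Curves with dense monodromy.}
By Jordan's theorem, the irreducible representations of the finite subgroups of \(S_i\) have bounded dimension. Choose an irreducible \(S_i\)-module \(N_i\) whose dimension exceeds this bound. By the restriction theorem (\cite{MR84}; see \cite[\S2]{BK08} for normal varieties), there is a non-empty Zariski open family \(\mathcal B\) of smooth complete intersection curves \(C\subset U\) on which the bundles associated with \(\fs_i\), \(N_i\) and \(\fs_i\otimes\fs_{i'}\) for \(i\neq i'\) are all stable.

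By \cite{NS65}, the adjoint bundles are unitary flat on \(C\), and their brackets are parallel. So \(P_S|_C\) is flat, and the closure \(\Gamma\) of its monodromy lies in a maximal compact subgroup \(K=\prod K_i\). The \(\fs_i\) are pairwise non-isomorphic irreducible \(\Gamma\)-modules, so the complexified Lie algebra of \(\Gamma\) is a sum of some of them. None is missing, since the irreducibility of \(N_i\) forces \(\Gamma\) to have infinite image in \(K_i\). Hence \(\Gamma=K\).

The reduction to \(K\) and the Killing form define a flat metric \(h_{i,C}\) on the \(i\)-th adjoint bundle over \(C\). It depends smoothly on \(C\) (cf.~\cite[\S1]{BK08}). For a real weight \(\mu\), let \(\Theta_{\mu,C}\) be the induced curvature form of \(\cL_\mu\) on \(Z_C\coloneqq\pi^{-1}(C)\), defined by linearity in \(\mu\). It vanishes along the horizontal leaves of the flat bundle \(Z_C\to C\). Each leaf is dense, because \(K\) is transitive on the flag variety.

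It follows that a quasi-plurisubharmonic function \(u\) on \(Z_C\) with \(\Theta_{\lambda,C}+dd^cu\geq0\) is constant. Indeed, \(u\) is subharmonic on the leaf through a maximum point, hence constant on this leaf. By density and upper semicontinuity, it equals its maximum everywhere.

\medskip\noindent\emph{Step 3. Independence of the curve.}
For very general \(C\in\mathcal B\), no \(s_j\) vanishes identically on \(Z_C\). We can write
\[
T_j|_{Z_C}=|\lambda_j|^{-1}(\Theta_{\lambda_j,C}+k_j\pi^*\omega_H)+dd^cu_j,\qquad\sup u_j=0.
\]
The smooth forms on the right converge to \(\Theta_{\lambda,C}\). By Step~2 and the compactness of normalised quasi-plurisubharmonic functions, \(u_j\to0\) in \(L^1(Z_C)\).

Let \(\mathcal Y\coloneqq\{(C,x):C\in\mathcal B,\ x\in C\}\). The map \(e\colon\mathcal Y\to U\), \((C,x)\mapsto x\), is smooth. Its image \(U'\) is big, since a complete intersection curve meets every divisor. For a smooth form \(\chi\) on \(Z\) of the appropriate degree, put
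\[
f_j(x)\coloneqq\int_{Z_x}T_j|_{Z_x}\wedge\chi,\qquad f(C,x)\coloneqq\int_{Z_x}\Theta_{\lambda,C}\wedge\chi.
\]
The function \(f_j\) is defined wherever \(s_j|_{Z_x}\neq0\), and \(f\) is continuous. By the above, \(f_j|_C\to f(C,\cdot)\) in \(L^1(C)\) for almost every \(C\). Thus \(f_j\circ e\to f\) locally in measure on \(\mathcal Y\), and a subsequence converges almost everywhere. So \(f\) agrees almost everywhere with a function of \(x\). By Fubini's theorem and continuity, \(f\) is constant on the fibres of \(e\). As \(\chi\) is arbitrary, \(\Theta_{\lambda,C}|_{Z_x}\) does not depend on the curve \(C\) through \(x\).

\medskip\noindent\emph{Step 4. Flatness.}
Choose \(i\) such that \(\lambda\) is non-zero on \(\fs_i\). The stabiliser of \(\Theta_{\lambda,C}|_{Z_x}\) in \(S_i\) contains \(K_i\). It is a proper subgroup, since a flag variety of \(S_i\) has no non-zero \(S_i\)-invariant \((1,1)\)-form. As \(K_i\) is a maximal proper closed subgroup of \(S_i\), the stabiliser equals \(K_i\). Hence \(h_{i,C}(x)\) is independent of \(C\).

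These metrics therefore define a smooth metric over \(U'\) which is flat on every \(C\in\mathcal B\). The tangent lines of these curves at any \(x\in U'\) are dense among all tangent lines, so the curvature vanishes. Thus \(\fs_i\) is flat, a contradiction.
\end{proof}

\section{Stable subsheaves of slope zero, the non-flat case}\label{sec:stable}

We return to the setting of Theorem~\ref{thm:fol}. A non-flat stable sheaf of slope zero can be pseudo-effective, for instance when it carries a quadratic form. In this section we use the Lie bracket to exclude such behaviour inside \(\cF\).

\begin{notation}\label{note:atiyah}
\leavevmode
\begin{enumerate}
\item Assume that \(\mu_{\max}(\cF)=0\), and let \(\cV\in\cC\) be the maximal destabilising subsheaf of \(\cF\). It is closed under the bracket, since there is no non-zero map \(\bigwedge^2\cV\to\cF/\cV\).
\item Let \(\cA\) be the sheaf of first order differential operators \(a\) on \(\cV\) whose symbol is a vector field \(\sigma(a)\in\cV\). It is an extension of \(\cV\) by \(\mathcal End\,\cV\) on a big open set, so \(\cA\in\cC\). Both \(\cV\) and \(\cA\) are compatible with quasi-\'etale covers. Let \(G\) and \(P\to U\) be attached to \(\cA\), where \(U\subseteq U_0\) and \(D|_U\) is smooth. We assume that \(G\) is connected and use Notation~\ref{note:levi}.
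\item By complete reducibility, \(L\) acts faithfully on the module \(V\) of \(\cV\). So the determinants of the composition factors of \(V\) span the characters of \(G\) over \(\mathbb Q\). By Corollary~\ref{cor:det}, Theorem~\ref{thm:van} applies.
\end{enumerate}
\end{notation}

\begin{theorem}\label{thm:stable}
Let \(Q\subseteq V\) be an irreducible \(G\)-submodule such that \(\cQ\) is not Hermitian flat. Then there is a non-flat simple ideal \(\fs\subseteq\fl\) which acts trivially on \(V/Q\) and satisfies \((\Sym^aQ)^{\fs}=0\) for all \(a>0\).
\end{theorem}

We first express the bracket in terms of \(G\)-modules. Let \(G_V\) be the image of \(G\) in \(\GL(V)\), with Lie algebra \(\fg_V=\fl\oplus\fr_V\), where \(\fr_V\) is the image of \(\fr\). The operators which come from the Atiyah algebra of the \(G_V\)-bundle induced by \(P\) form a subobject \(\cA'\subseteq\cA\). Its module \(\fa\) sits in an exact sequence
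\[
0\longrightarrow\fg_V\longrightarrow\fa\xrightarrow{\ \sigma\ }V\longrightarrow0.
\]
For local sections \(a,a'\) of \(\cA'\), the torsion
\[
\tau(a,a')\coloneqq a(\sigma a')-a'(\sigma a)-[\sigma a,\sigma a']
\]
is \(\cO\)-bilinear. So it defines a \(G\)-equivariant map \(\tau\colon\bigwedge^2\fa\to V\), with \(\tau(A,a)=A(\sigma a)\) for \(A\in\fg_V\).

Fix an \(L\)-equivariant section \(s\colon V\to\fa\) of \(\sigma\). For \(x\in\fr\) and \(u,w\in V\), put
\[
t_u(w)\coloneqq\tau(su,sw),\qquad\Phi_x(u)\coloneqq x\cdot s(u)-s(xu)\in\fg_V,
\]
and let \(b_x(u)\in\fl\) be the \(\fl\)-component of \(\Phi_x(u)\). These expressions are \(L\)-equivariant in all their arguments. Since \(\fr\) kills \(Q\), applying \(x\) to \(\tau(su,sw)\) gives
\begin{equation}\label{eq:torsion}
[x,t_u](w)=\Phi_x(u)w-b_x(w)u\qquad(u\in Q,\ w\in V).
\end{equation}
Write \(\fr=\fr'\oplus\fr''\) as an \(L\)-module, where \(\fr'\) is the isotypic component of type \(Q^\vee\). Let \(v\in Q\) be a highest weight vector, of weight \(\lambda\). By Theorem~\ref{thm:van}(1), \(|\lambda|>0\).

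\begin{lemma}\label{lem:bend}
There is \(x\in\fr''\) with \(b_x(v)v\notin\CC v\).
\end{lemma}

\begin{proof}
If \(x\in\fr'\) is a weight vector, then \(b_x(v)v\) has weight \(2\lambda-\mu\) for a weight \(\mu\) of \(Q\). Since \(2\lambda-\mu\geq\lambda\), it lies in \(\CC v\). So if the lemma fails, then \(\Phi_x(v)v=b_x(v)v\in\CC v\) for all \(x\in\fr\).

Let \(\Pi\subseteq G\) and \(\fp\subseteq\fg_V\) be the stabilisers of \(\CC v\), and let \(\pi\colon Z\coloneqq P/\Pi\to U\). The bundle \(T_Z\times_{\pi^*T_U}\pi^*\cV\) is associated with the \(\Pi\)-module \(\fa/\fp\), and it is a subsheaf of \(T_Z(-\log\pi^*D)\). The line spanned by \(s(v)\) in \(\fa/\fp\) is stable under \(\Pi\cap L\). It is fixed by \(R\), since \(x\cdot s(v)=\Phi_x(v)\in\fp\). Hence the tautological line bundle \(\cL\subset\pi^*\cQ\) lifts to a subsheaf of \(T_Z(-\log\pi^*D)\).

Now \(\cL^{-1}\) is \(\pi\)-ample, and \(\pi_*\cL^{-a}\) is \(\cM_{a\lambda}^\vee\) for \(a\geq0\) and zero for \(a<0\). Choose a compactification \(\overline Z\) in which the complement \(\Delta\) of \(Z\setminus\pi^*D\) is an snc divisor. Theorem~\ref{thm:van}(2) and Lemma~\ref{lem:mov} give a movable class \(\beta\) for which any extension of \(\cL\) to a subsheaf of \(T_{\overline Z}(-\log\Delta)\) has degree one. This subsheaf maps non-trivially into \(\pi^*\cF\), contradicting Proposition~\ref{prop:vertical}.
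\end{proof}

We do not know at this point that \(\cQ\) is closed under the bracket. The following trace computation takes the place of that property.

\begin{lemma}\label{lem:trace}
Let \(x\in\fr''\) and \(u,w\in Q\). Then \(b_x(u)w=b_x(w)u\), and \(b_x(u)\) acts trivially on \(V/Q\).
\end{lemma}

\begin{proof}
The pairing \((y,u)\mapsto\tr_V(y\,t_u)\) on \(\fr''\times Q\) is \(L\)-invariant, so it vanishes by Schur's lemma. For \(e\in\fl\) we get
\[
\tr_V(e[x,t_u])=\tr_V([e,x]t_u)=0.
\]
Compose \eqref{eq:torsion} with \(e\) and take the trace in \(w\). We have \(\tr_V(e\,\fr_V)=0\), because \(\fr\) kills the composition factors of \(V\). Also, the map \(w\mapsto e\,b_x(w)u\) has image in \(Q\). Therefore
\[
\tr_V(e\,b_x(u))=\tr_Q\big(w\mapsto e\,b_x(w)u\big).
\]
Give \(V\) a Hermitian product invariant under a maximal compact subgroup of \(L\). Then \(\fl\) is closed under adjoints and preserves \(Q^\perp\). Let \(u_i\) be an orthonormal basis of \(Q\). Take \(u=u_i\) and \(e=b_x(u_i)^*\), and sum over \(i\). This gives
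\[
\sum_i\|b_x(u_i)\|^2=\sum_{i,j}\langle b_x(u_j)u_i,\,b_x(u_i)u_j\rangle,
\]
where \(\|\cdot\|\) is the Hilbert--Schmidt norm on \(\End V\). Equivalently,
\[
\sum_i\|b_x(u_i)|_{Q^\perp}\|^2+\frac12\sum_{i,j}|b_x(u_i)u_j-b_x(u_j)u_i|^2=0.\qedhere
\]
\end{proof}

Let \(\fl_Q\) be the image of \(\fl\) in \(\End Q\). Its \emph{prolongation} \(\fl_Q^{(1)}\) is the space of symmetric bilinear maps \(b\colon Q\times Q\to Q\) with \(b(u,\cdot)\in\fl_Q\) for all \(u\).

\begin{lemma}\label{lem:prolong}
Suppose that \(b(v,v)\notin\CC v\) for some \(b\in\fl_Q^{(1)}\). Then exactly one simple ideal \(\fs\subseteq\fl\) acts non-trivially on \(Q\), and \((\Sym^aQ)^{\fs}=0\) for all \(a>0\).
\end{lemma}

\begin{proof}
Since \(\dim Q>1\), at least one simple ideal acts non-trivially. If two do, then \(Q=Q_1\otimes Q_2\) with \(\dim Q_i\geq2\), we have \(v=v_1\otimes v_2\), and all elements of \(\fl_Q\) have the form \(A_1\otimes1+1\otimes A_2\). Choose \(w_2\in Q_2\setminus\CC v_2\). Let \((A_1,A_2)\) and \((A_1',A_2')\) represent \(b(v,\cdot)\) and \(b(v_1\otimes w_2,\cdot)\). By symmetry of \(b\),
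\[
A_1v_1\otimes w_2\equiv A_1'v_1\otimes v_2\pmod{v_1\otimes Q_2}.
\]
So \(A_1v_1\in\CC v_1\), and likewise \(A_2v_2\in\CC v_2\). Then \(b(v,v)\in\CC v\), a contradiction. Hence \(\fl_Q\subseteq\fs\oplus\CC\,\mathrm{id}\) for a single ideal \(\fs\).

Suppose that there is a non-constant homogeneous \(\fs\)-invariant polynomial \(\varphi\) on \(Q^\vee\). Its factors are invariant, so we may take it irreducible. Its gradient \(\nabla\varphi\) has values in \(Q\). For any \(b\in\fl_Q^{(1)}\), invariance and Euler's formula give a linear form \(\ell\) on \(Q\) with
\begin{equation}\label{eq:euler}
\langle p,b(u,\nabla\varphi(p))\rangle=\ell(u)\varphi(p)\qquad(p\in Q^\vee,\ u\in Q).
\end{equation}
Differentiating in the direction \(q\in Q^\vee\), we get
\[
\langle q,b(u,\nabla\varphi(p))\rangle+\langle p,b(u,\partial_q\nabla\varphi(p))\rangle=\ell(u)\langle q,\nabla\varphi(p)\rangle.
\]
Let \(p\) be a smooth point of \(\{\varphi=0\}\), and set \(u\coloneqq\nabla\varphi(p)\neq0\). The second term vanishes, by the symmetry of \(b\) and \eqref{eq:euler}. So \(b(u,u)=\ell(u)u\). Thus the closed \(L\)-stable cone
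\[
\{u\in Q: b(u,u)\wedge u=0\text{ for all }b\in\fl_Q^{(1)}\}
\]
is non-zero. By Borel's fixed point theorem it contains \(v\), a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Take \(x\) as in Lemma~\ref{lem:bend}. By Lemma~\ref{lem:trace}, the map \((u,w)\mapsto b_x(u)w\) lies in \(\fl_Q^{(1)}\). Let \(\fs\) be given by Lemma~\ref{lem:prolong}. It is non-flat because \(|\lambda|>0\). The annihilator of \(V/Q\) in \(\fl\) is an ideal containing \(b_x(v)\). This element is not a scalar on \(Q\), so it has a non-zero component in \(\fs\). Hence the ideal contains \(\fs\).
\end{proof}

\section{Proof of Theorem~\ref{thm:fol}}\label{sec:proof}

It remains to deal with extensions, since \(\cV\) need not be polystable. The next proposition shows that a non-flat stable subsheaf can always be discarded.

\begin{proposition}\label{prop:discard}
In Notation~\ref{note:atiyah}, let \(\cQ\subseteq\cE\) be subobjects of \(\cV\). Suppose that \(\cE\) is pseudo-effective, and that \(\cQ\) is stable and not Hermitian flat. Then \(\cE\) has a pseudo-effective subobject \(\cE'\) with \(\cE'\cap\cQ=0\).
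\end{proposition}

\begin{proof}
Put \(\cW\coloneqq\cE/\cQ\), and let \(\fs\) be as in Theorem~\ref{thm:stable}. Let
\[
\pi\colon Z\coloneqq\PP(\cQ)\times_U\mathrm{Flag}(\cW)\longrightarrow U.
\]
Let \(\xi\) be the tautological quotient line bundle of \(\pi^*\cQ\), and \(\xi_1,\dots,\xi_s\) the graded pieces of the universal full flag of \(\pi^*\cW\). Fix \(p\colon\overline Z\to X\) as in Lemma~\ref{lem:mov}.

\medskip\noindent\emph{Step 1. A movable class.}
The algebra of \(\fs\)-highest weight vectors in \(\Sym^\bullet Q\) is generated by finitely many homogeneous weight vectors of positive degree. Their weights are non-zero by Theorem~\ref{thm:stable}. Since \(\fs\) is non-flat and acts trivially on \(W\), there is \(\delta>0\) with the following property: for every rational representation \(N\) of \(\GL(W)\), all composition factors \(M_\mu\) of \(\Sym^aQ\otimes N\) satisfy \(|\mu|\geq\delta a\).

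The direct image of \(a\xi+\sum a_i\xi_i\) is zero or is associated with such a module. By Theorem~\ref{thm:van}(2), if \(a\xi+\sum a_i\xi_i+k\pi^*H\) has a non-zero section, then \(\delta a\leq c_0k\). So Lemma~\ref{lem:mov} gives a movable class \(\beta_0\) with \(\xi\cdot\beta_0=-1\) and \(\xi_i\cdot\beta_0=0\).

Let \(d\geq1\) be the relative dimension of \(\pi\), and \(A\) an ample divisor on \(\overline Z\). Put
\[
\beta_1\coloneqq(p^*H)^nA^{d-1},\qquad\beta_2\coloneqq(p^*H)^{n-1}A^d,\qquad\beta\coloneqq\beta_0+\varepsilon(\beta_1+\beta_2),
\]
with \(\varepsilon>0\) so small that \(\xi\cdot\beta<0\). All these classes are movable and vanish on the divisors in \(\overline Z\setminus Z\). The bundle \(\pi^*\cW\) is semistable of slope zero for each \(\beta_i\). For \(\beta_0\), it is filtered by line bundles of degree zero. For \(\beta_1\), it is trivial on the fibres. A multiple of \(\beta_2\) is represented by a covering family of curves which are finite over general complete intersection curves of high degree in \(X\), and \(\cW\) is semistable on the latter.

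\medskip\noindent\emph{Step 2. A partial splitting.}
Let \(\cE_Z\) be the quotient of \(\pi^*\cE\) by the kernel of \(\pi^*\cQ\to\xi\). We have an exact sequence
\[
0\longrightarrow\xi\longrightarrow\cE_Z\longrightarrow\pi^*\cW\longrightarrow0,
\]
and \(\pi_*\cE_Z=\cE\). Let \(\cG\subseteq\cE_Z\) be the part, possibly zero, of the \(\beta\)-Harder--Narasimhan filtration with non-negative slopes. Then \(\cG\cap\xi=0\), since otherwise \(\cG\) would have negative degree. So \(\cG\) embeds in \(\pi^*\cW\), and both \(\cG\) and its saturation there have degree zero for each \(\beta_i\).

The class \(\beta_2\) is positive on every prime divisor meeting \(Z\). Hence the reflexive sheaf \(\cG\) is saturated in \(\pi^*\cW\). On a general fibre of \(\pi\), it is a saturated subsheaf of degree zero in a trivial bundle, so it is constant. Thus \(\cG=\pi^*\cW'\) for a saturated subsheaf \(\cW'\subseteq\cW\), which has degree zero because \(\cG\) has \(\beta_2\)-degree zero. By adjunction, the inclusion \(\pi^*\cW'\to\cE_Z\) gives a lift \(\cW'\to\cE\). Its image \(\cE'\) is a subobject with \(\cE'\cap\cQ=0\), and \(\cE_Z/\cG\) is a quotient of \(\pi^*(\cE/\cE')\).

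\medskip\noindent\emph{Step 3. Pseudo-effectivity.}
Let \(x\in U\). As \(z\) runs over \(Z_x\), the subspaces \((\cE_Z/\cG)_z^\vee\) cover \((\cE/\cE')_x^\vee\). So a non-zero section of \(\Sym^a\cE'\otimes\Sym^b(\cE/\cE')\otimes\cO(kH)\) induces a non-zero section of
\[
\Sym^a\cG\otimes\Sym^b(\cE_Z/\cG)\otimes\pi^*\cO(kH).
\]
Taking slopes, we get \(0\leq b\,\mu_{\beta,\max}(\cE_Z/\cG)+k\,(p^*H\cdot\beta)\). Since \(\mu_{\beta,\max}(\cE_Z/\cG)<0\), Lemma~\ref{lem:lead} shows that \(\cE'\) is pseudo-effective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fol}]
One direction is Lemma~\ref{lem:easy}. Let \(\cE\subseteq\cF\) be pseudo-effective. By Corollary~\ref{cor:det}, \(\mu_{\max}(\cE)\leq0\). Let \(\cE_0\) be the part of slope zero in its Harder--Narasimhan filtration. All slopes of \(\cE/\cE_0\) are negative, so \(\cE_0\) is pseudo-effective by Lemma~\ref{lem:lead}. Hence \(\mu_{\max}(\cF)=0\), and we may assume that \(\cE\) is a subobject of \(\cV\).

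We may also pass to a quasi-\'etale cover \(\gamma\). Indeed, \((*)\) holds on \(\gamma^{-1}(X^\circ)\) by Notation~\ref{note:basic}(3), and \(\gamma^*\cE\) is pseudo-effective. If \(\gamma^*\cE\) contains a Hermitian flat sheaf \(\cN\neq0\), then the trace gives a non-zero map from the Hermitian flat sheaf \(\gamma_*\cN\) to \(\cE\). Its image is Hermitian flat by Notation~\ref{note:hol}(4).

So we may assume that \(G\) is connected. Choose a pseudo-effective subobject of \(\cE\) of minimal rank. By Proposition~\ref{prop:discard}, each of its stable subobjects is Hermitian flat.
\end{proof}

Take \(\cF=T_X(-\log D)\) and \(U_0=X_{\reg}\). If \(X_{\reg}\setminus D\) is not log uniruled, then \((*)\) holds by Notation~\ref{note:basic}(3). This proves the equivalence of (1) and (2) in Theorem~\ref{thm:main}.

\section{Smooth varieties and normal surfaces, Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:surface}}\label{sec:geom}

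In this last section, \(X_{\reg}\setminus D\) is not log uniruled and \(\cT\coloneqq T_X(-\log D)\). This hypothesis passes to quasi-\'etale covers. The algebraic group \(\Aut^0(X,D)\) has Lie algebra \(H^0(X,\cT)\) and contains no \(\mathbb G_a\). So it is a semi-abelian variety, by Chevalley's theorem.

\begin{lemma}\label{lem:dlog}
Let \(g\colon Y\dashrightarrow B\) be an almost holomorphic fibration of a projective manifold, and \(\cE\subseteq T_Y\) a locally free subsheaf tangent to its fibres. Suppose that, on the geometric generic fibre, \(v\mapsto v(f)/f\) is a non-zero regular section of \(\cE^\vee\) for some rational function \(f\). Then \(H^0(Y',\gamma^*\cE^\vee)\neq0\) for some finite cover \(\gamma\colon Y'\to Y\).
\end{lemma}

\begin{proof}
The function \(f\) is defined over a finite extension \(K\) of \(\CC(B)\). Let \(Y'\) be the normalisation of \(Y\) in \(\CC(Y)\otimes_{\CC(B)}K\). We need only check regularity along a prime divisor \(\Gamma\subset Y'\) which does not dominate \(B\). Some \(t\in\CC(B)\) has non-zero order along \(\gamma(\Gamma)\). A local section \(v\) of \(\cE\) kills \(t\), so it is tangent to \(\gamma(\Gamma)\). It therefore lifts to a vector field tangent to \(\Gamma\), and \(v(f)/f\) is regular at the generic point of \(\Gamma\).
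\end{proof}

Suppose now that \(X\) is smooth, with a K\"ahler form \(\omega\). For a Hermitian flat subsheaf \(\cE\subseteq\cT\), the contraction \(v\mapsto\iota_v\omega\) defines a class \(\alpha(\cE)\in H^1(X,\cE^\vee)\). We shall use the identity
\begin{equation}\label{eq:contract}
\theta(v)\,\omega^n=n\,\theta\wedge\iota_v\omega\wedge\omega^{n-1}
\end{equation}
for a \((1,0)\)-form \(\theta\) and a \((1,0)\)-vector field \(v\).

\begin{lemma}\label{lem:torus}
If \(\alpha(\cE)=0\) for a Hermitian flat subsheaf \(0\neq\cE\subseteq\cT\), then condition (a) of Theorem~\ref{thm:main} holds.
\end{lemma}

\begin{proof}
Suppose first that \(\cE\) is trivial. By \eqref{eq:contract} and Stokes' theorem, its sections are killed by all holomorphic \(1\)-forms. So they lie in the Lie algebra of the subgroup of \(\Aut^0(X,D)\) acting trivially on the Albanese variety. This subgroup is affine \cite{Lie78}, hence its identity component is a torus.

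In general, pass to a finite \'etale cover and a direct summand. We may then assume that the monodromy \(\rho\) of \(\cE\) is irreducible, with connected Zariski closure \(G\). By Selberg's lemma, we may also assume that \(\rho\) and the induced representation \(\bar\rho\) in \(G/Z(G)\) have torsion-free images. It suffices to show that \(\rho\) is trivial. Suppose not. Then no subgroup of finite index in \(\pi_1(X)\) fixes a non-zero vector. So \(\cE^\vee\) has no non-zero section on any finite cover of \(X\). In particular, \(\cE\) is tangent to the fibres of the Albanese map.

The Shafarevich map \(X\dashrightarrow B_1\) of \(\bar\rho\) is an almost holomorphic fibration, and \(\bar\rho\) has finite image on its general fibre. Since the image of \(\bar\rho\) is torsion-free with semisimple Zariski closure, \(B_1\) is a point or of general type \cite[\S6]{CCE15}. Parallel sections of \(\cE\) on the universal cover are bounded, hence complete, vector fields. If \(\cE\) were not tangent to the fibres, their flows would give a meromorphic map \(\CC\times\mathbb D^{\dim B_1-1}\dashrightarrow B_1\) of maximal rank, where \(\mathbb D\) is the disc. This is impossible for a variety of general type \cite{KO75}.

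Let \(X\dashrightarrow B\) be the Stein factorisation of the product of the two maps, and \(X_b\) a very general fibre. Both \(\bar\rho\) and \(\det\rho\) have finite image on \(\pi_1(X_b)\), so \(\rho\) is trivial there. Moreover, \(X_b\setminus D\) is not log uniruled. By the first paragraph, \(\cE|_{X_b}\) is spanned by vector fields of a torus action. For a suitable rational eigenfunction \(f\) of this torus, \(v\mapsto v(f)/f\) is a non-zero regular section of \(\cE^\vee|_{X_b}\). As \(b\) is very general, the same holds on the geometric generic fibre. Lemma~\ref{lem:dlog} now gives a contradiction.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:main}]
In case (a), we may take the cover to be Galois. The product of the conjugates of a logarithmic vector field is then a non-zero section of some \(\Sym^m\cT\), so (1) holds. In case (b), the factor \(\CC^r\) defines a Hermitian flat subbundle of \(\cT\).

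Conversely, assume that (2) holds and (a) fails. Let \(\cE\neq0\) be the sum of all Hermitian flat subsheaves of \(\cT\). It is Hermitian flat by Notation~\ref{note:hol}(4), say of rank \(r\). By Hodge theory, the conjugate of the harmonic representative of \(\alpha(\cE)\) is a closed holomorphic form \(\theta\in H^0(X,\Omega^1_X\otimes\cE)\).

The endomorphism \(\theta|_{\cE}\) of \(\cE\) is parallel. Let \(\cE'\) be its kernel, and \(\theta'\) the orthogonal projection of \(\theta\) to \(\Omega_X^1\otimes\cE'\). By \eqref{eq:contract} and Stokes' theorem, \(\int_X\tr(\theta'|_{\cE'})\,\omega^n\) is a non-zero constant times \(\|\theta'\|^2\). The integrand vanishes, so \(\theta'=0\) and \(\alpha(\cE')=0\). Lemma~\ref{lem:torus} gives \(\cE'=0\). Composing \(\theta\) with a parallel automorphism, we may assume that \(\theta|_{\cE}=\mathrm{id}\).

The bracket of parallel local sections defines a map \(\bigwedge^2\cE\to\cT\). Its image is Hermitian flat, so it lies in \(\cE\). As \(\theta\) is closed, \(\theta([v,w])=0\) for parallel \(v,w\), and hence \([v,w]=0\). So the parallel sections generate an action of \(\CC^r\) on the universal cover \(\widetilde X\) which preserves the preimage of \(D\). A primitive \(\Psi\colon\widetilde X\to\CC^r\) of \(\theta\) satisfies \(\Psi(t\cdot x)=t+\Psi(x)\). Thus \(\widetilde X\cong\CC^r\times\Psi^{-1}(0)\). The deck transformations preserve \(\cE\), its metric and \(\ker\theta\), which gives (b).
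\end{proof}

We turn to surfaces, where \(X\) is again only normal.

\begin{lemma}\label{lem:torsion}
If \(\dim X=2\), every reflexive subsheaf \(\cL\subset\cT\) of rank one and slope zero is torsion in the class group.
\end{lemma}

\begin{proof}
By Corollary~\ref{cor:det}, \(\cL\) is saturated. Take a resolution \(p\colon Y\to X\) on which the induced foliation \(\cG\) has reduced singularities and \(\Delta\coloneqq p^{-1}(D\cup X_{\mathrm{sing}})\) is snc. Let \(\Delta'\) be the non-invariant part of \(\Delta\). The dual of \(T_{\cG}\cap T_Y(-\log\Delta)\) is \(K_{\cG}+\Delta'\). It agrees with \(\cL^\vee\) over a big open set, and has degree zero on \(p^*H\). It suffices to show that \(\kappa(K_{\cG}+\Delta')\geq0\), since an effective divisor of degree zero on \(p^*H\) is exceptional.

If \(K_{\cG}\) is pseudo-effective, then \(K_{\cG}\cdot p^*H=0\). So \(K_{\cG}\) has numerical dimension zero, by the Hodge index theorem. McQuillan's theorem then gives \(\kappa(K_{\cG})=0\) (see \cite[\S5]{Bru02}). Otherwise \(\cG\) is a \(\PP^1\)-fibration, by Miyaoka's theorem (see \cite{Bru02}). The geometric generic fibre meets \(\Delta\) in at least two points \(a,b\), because \(K_Y+\Delta\) is pseudo-effective. We conclude by applying Lemma~\ref{lem:dlog} to a function with divisor \(a-b\).
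\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:surface}]
Multiplying Galois conjugates gives (3)\(\Rightarrow\)(2), and (2)\(\Rightarrow\)(1) is clear. By log abundance for surfaces, \(X_{\reg}\setminus D\) has non-negative logarithmic Kodaira dimension. If \(\mu(\cT)=0\), it follows that this dimension is zero and that \(K_X+D\) is torsion.

Assume (1). By Theorem~\ref{thm:main}, \(\cT\) has a non-zero Hermitian flat subsheaf. If its rank is two, it equals \(\cT\). Then \(X_{\reg}\setminus D\) has logarithmic Kodaira dimension zero, so it is special \cite{Cam11}. Reductive representations of its fundamental group therefore have virtually abelian image \cite[Theorem~4.1]{CDY25}. Hence in all cases \(\cT\) has a Hermitian flat subsheaf of rank one after a quasi-\'etale cover. By Lemma~\ref{lem:torsion}, this subsheaf becomes trivial on a further cover, and (3) follows.

The number \(\kappa(\cT)\) is invariant under quasi-\'etale covers, since a Galois cover induces an integral extension of the algebras of symmetric tensors. So we may assume that \(h^0(X,\cT)=d\). As \(\mu_{\max}(\cT)\leq0\), the evaluation map \(\cO_X^{\oplus d}\to\cT\) is injective. Hence \(d\leq2\), and if \(d=2\), then \(\cT\) is trivial and \(\kappa(\cT)=1\).

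Let \(d=1\). If \(\mu(\cT)<0\), then \(\cT/\cO_X\) has negative slope, so \(h^0(X,\Sym^m\cT)=1\) for all \(m\). If \(\mu(\cT)=0\), we may assume after a further cover that \(K_X+D\sim0\). Then \(\cT\) is a non-split extension of \(\cO_X\) by \(\cO_X\) in \(\cC\). Its holonomy group is \(\mathbb G_a\), acting non-trivially on \(\CC^2\), and again \(h^0(X,\Sym^m\cT)=1\). In both cases \(\kappa(\cT)=0\).
\end{proof}

When \(X\) is smooth and \(D=0\), the group in Corollary~\ref{cor:surface} is an abelian variety, and it splits off after an \'etale cover by \cite{Lie78}. This recovers the description and the formula for the Iitaka dimension in \cite{JLZ23}. Our last example shows that the statements above cannot be simplified.

\begin{example}\label{exa:conic}
\leavevmode
\begin{enumerate}
\item Let \(D\subset\PP^2\) be the union of the conic \(xy=1\) and the line at infinity. The pair is snc, \(K_{\PP^2}+D\sim0\), and \(x\partial_x-y\partial_y\) is a section of \(\cT\). So \(\cT\) is pseudo-effective. However, \(c_2(\cT)=e(\PP^2\setminus D)=1\). Thus \(\cT\) has no non-zero Hermitian flat direct summand, and ``subsheaf'' cannot be replaced by ``direct summand'' in Theorem~\ref{thm:main}. The vector field lifts to the blow-up of the origin. There the log canonical divisor is effective but not nef, and \(c_2(\cT)=2\), so \(\cT\) has no non-zero direct summand with \(c_1=0\).
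\item A quintic del Pezzo surface has big tangent bundle \cite[Theorem~1.2]{HLS22}. It is simply connected and has no vector fields. So the hypothesis on \(X_{\reg}\setminus D\) cannot be dropped.
\item In case (b) of Theorem~\ref{thm:main}, the linear part of the action on \(\CC^r\) can be infinite. This happens for Faltings' families of abelian fourfolds over compact curves \cite[\S4]{PT13}.
\end{enumerate}
\end{example}

\end{document}
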